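\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\bf\LARGE Escape of energy to infinite frequency along a\\[3pt] non-transversal heteroclinic chain\\[5pt] in the cubic Schr\"odinger equation}
\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the resonant system of the cubic nonlinear Schr\"odinger equation (NLS) on $\T^2$. For every $\varepsilon>0$ we construct a smooth solution in which a fraction $1-\varepsilon$ of the conserved kinetic energy escapes to infinity: at each large time $t$ it is located at frequencies of order $\sqrt t/\log t$. In particular the orbit is not precompact in the energy space. We also show that $\varepsilon=0$ is impossible. As a consequence, the same escape of energy takes place for small solutions of the defocusing cubic NLS on $\R\times\T^2$. The solution shadows an infinite chain of non-transversal heteroclinic connections, supported on an infinite set of frequencies which we build in the Gaussian integers. The shadowing relies on direct estimates, and the exact transition times are prescribed by a version of the dropping dimensions mechanism of Delshams, Simon and Zgliczy\'nski.
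\end{abstract}

\textbf{keywords:} energy cascade, resonant system, heteroclinic chain, non-transversal intersection, shadowing

\textbf{MSC:} 35Q55, 37K45, 37C50

\tableofcontents

\section{Introduction and main results}

This paper is about the fate of the kinetic energy in the equation
\begin{equation}\label{eq:NLS}
 i\partial_tu+\Delta u=|u|^2u
\end{equation}
on $\T^2$ and on $\R\times\T^2$, and in the resonant system that governs its small solutions. The theory of weak turbulence predicts that energy flows to higher and higher frequencies. Rigorous results usually express this flow through the growth of the $H^s$ norms, $s>1$, which is a weaker property. A mode of frequency $N$ and amplitude $N^{-s}$ has $H^s$ norm of order one, but its energy $N^{2-2s}$ tends to zero. An orbit can therefore be unbounded in every $H^s$, $s>1$, and still be precompact in $H^1$. The question we address concerns the energy itself:
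\begin{quote}
\emph{Can a fixed amount of energy leave every bounded set of frequencies as $t\to\infty$?}
\end{quote}
To our knowledge this was open in all three settings. We answer it affirmatively for the resonant system and for $\R\times\T^2$.

Our construction is related to the geometric description of the toy model of~\cite{CK} given by Delshams and Zgliczy\'nski~\cite{DZ}, following their work with Simon~\cite{DSZ}. They shadow a chain of non-transversal heteroclinic connections by \emph{dropping dimensions}. Each transition uses up one of the free directions of a set of initial conditions, and the block diagonal form of the dynamics along the connections prevents this direction from interfering later. An unstable direction that cannot be controlled in this way is treated as an entry direction, by keeping it sufficiently small. Their chains are finite, because they have finitely many directions to spend. We exhibit inside the resonant system an infinite chain which offers a new direction at every transition, and along which the frequency doubles again and again with a summable loss of energy.

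\subsection{The resonant system}

We identify $\Z^2$ with $\Z[i]$ and write $p\cdot p'=\re(p\,\overline{p'})$. The resonant system is
\begin{equation}\label{eq:RS}
 i\dot a_p=\sum_{\substack{p_1-p_2+p_3=p\\ |p_1|^2-|p_2|^2+|p_3|^2=|p|^2}}a_{p_1}\overline{a}_{p_2}a_{p_3},\qquad p\in\Z^2 .
\end{equation}
The conditions in the sum say that $p,p_1,p_2,p_3$ are consecutive vertices of a rectangle, possibly degenerate. Let $\|a\|_{h^s}^2=\sum(1+|p|^2)^s|a_p|^2$, and call $a$ \emph{smooth} if all these norms are finite. System~\eqref{eq:RS} is globally well posed for smooth data~\cite[Section~4]{HPTV}. It preserves the mass $M=\sum|a_p|^2$, the \emph{kinetic energy} $E=\sum|p|^2|a_p|^2$, and the Hamiltonian $H$, which is the mean value over $(t',\mathbf y)\in\T\times\T^2$ of $\big|\sum a_pe^{i(p\cdot\mathbf y-|p|^2t')}\big|^4$.

Bourgain~\cite{B} asked whether the Sobolev norms of a solution of~\eqref{eq:NLS} on the torus can be unbounded. Colliander, Keel, Staffilani, Takaoka and Tao~\cite{CK} obtained arbitrarily large finite growth, and Guardia and Kaloshin~\cite{GK} estimated the time it takes. Hani~\cite{H} found unbounded orbits of~\eqref{eq:RS}. Hani, Pausader, Tzvetkov and Visciglia~\cite{HPTV} made this quantitative and transferred it to $\R\times\T^2$. Their resonant solution is a sum of non-interacting finite cascades, each of which keeps its own energy, so its orbit is precompact in $h^1$. Very recently Chen~\cite{Ch} constructed, for each $s>1$, solutions of~\eqref{eq:NLS} on $\T^2$ whose $H^s$ norm tends to infinity. His basic construction accumulates modes of amplitude about $N^{-s}$, as above, and no loss of energy at infinity is asserted. Such a loss is known for other resonant Hamiltonian systems, whose coefficients are designed to admit explicit solutions~\cite{BG,BC}.

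Put
\[
 N(t)=1+\frac{\sqrt t}{\log(2+t)},\qquad \mathcal S_C(t)=\{p\in\Z^2:\ C^{-1}N(t)\le|p|\le CN(t)\}.
\]
We write $f\asymp g$ when $f/g$ is bounded above and below by positive constants. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\varepsilon\in(0,1)$ there are a smooth solution $a$ of~\eqref{eq:RS} with $E>0$ and a constant $C$ such that
\begin{equation}\label{eq:main}
 \sum_{p\in\mathcal S_C(t)}|p|^2|a_p(t)|^2\ \ge\ (1-\varepsilon)E\qquad\text{for all }t\ge0 .
\end{equation}
Moreover $\sup_{t\ge0}\|a(t)\|_{\ell^1}<\infty$, and $\|a(t)\|_{h^s}\asymp N(t)^{s-1}$ on $t\ge0$ for each $s\ge1$. The same statement holds with $N(t)$ replaced by $(1+t)^{1/3}$ and with a real analytic initial condition, that is, with $a_p(0)$ decaying exponentially in $|p|$.
\end{theorem}

\begin{rem}
Every weak limit of $a(t)$ in $h^1$ as $t\to\infty$ has energy at most $\varepsilon E$. Thanks to the symmetry $a(t)\mapsto\lambda a(\lambda^2t)$, the initial condition can be taken as small as we like.
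\end{rem}

The fraction $1-\varepsilon$ cannot be replaced by $1$.

\begin{theorem}\label{thm:sharp}
For every smooth solution of~\eqref{eq:RS} with $E>0$ there is $R$ such that
\[
 \inf_{t}\sum_{|p|\le R}|p|^2|a_p(t)|^2>0 .
\]
\end{theorem}

\subsection{The Schr\"odinger equation}

Let $\Pi_{C,t}$ be the projection onto the modes whose $\T^2$-frequency belongs to $\mathcal S_C(t)$, with the first choice of $N(t)$.

\begin{theorem}\label{thm:guide}
Let $\varepsilon\in(0,1)$ and let $m\ge30$ be an integer. There are a solution $U\in C((0,\infty);H^m)$ of~\eqref{eq:NLS} on $\R\times\T^2$, with $0<\|U\|_{L^2}\le\varepsilon$, and a constant $C$ such that for all large $t$
\[
 \|\nabla\Pi_{C,\log t}\,U(t)\|_{L^2}^2\ge(1-\varepsilon)\|\nabla U(t)\|_{L^2}^2 .
\]
Moreover $\|\nabla U(t)\|_{L^2}$ has a positive limit, and for each $1\le s\le m$ and large $t$
\[
 \|U(t)\|_{H^s}\asymp\Big(\frac{\sqrt{\log t}}{\log\log t}\Big)^{s-1}.
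\]
\end{theorem}

\begin{rem}
The solutions of~\cite[Corollary~1.3]{HPTV} satisfy $\|U(t_k)\|_{H^s}\gtrsim\exp(c\sqrt{\log\log t_k})$ along a sequence of times, for integers $s\ge30$. For us the growth of norms is a by-product, and the point of Theorem~\ref{thm:guide} is its first inequality.
\end{rem}

On the torus we can follow the cascade for a long but finite time.

\begin{theorem}\label{thm:torus}
Let $a,\varepsilon,C$ be as in the first part of Theorem~\ref{thm:main}, and let $u_0=\sum a_p(0)e^{ip\cdot\mathbf y}$. There is $c_0>0$ such that, for all small $\mu>0$, the solution of~\eqref{eq:NLS} on $\T^2$ with $u(0)=\mu u_0$ satisfies
\[
 \|\nabla\Pi_{C,\mu^2t}\,u(t)\|_{L^2}^2\ge(1-2\varepsilon)\|\nabla u(t)\|_{L^2}^2\qquad\text{for }0\le t\le c_0\mu^{-2}\log(1/\mu).
\]
\end{theorem}

\begin{rem}
Thus a single smooth profile, taken with small amplitude, sends most of its energy to arbitrarily high frequencies. In~\cite{CK,GK} the profile depends on the target. Carles and Faou~\cite{CF} use a fixed profile, but their lower bounds for the high modes are powers of $\mu$. We do \emph{not} prove that energy escapes to infinity along a single orbit of~\eqref{eq:NLS} on $\T^2$.
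\end{rem}

The paper is organized as follows. Section~\ref{sec:set} introduces the set of frequencies. In Section~\ref{sec:toy} we reduce~\eqref{eq:RS} on this set to a new toy model system and describe its heteroclinic chain. Section~\ref{sec:encl} contains the estimates for the trajectories close to the chain. In Section~\ref{sec:drop} we drop one dimension per transition to obtain an orbit with prescribed transition times, and the main theorems are proved in Section~\ref{sec:proofs}. The verification that our set has no unwanted resonances is postponed to Appendix~\ref{app:set}.

\section{The set of frequencies}\label{sec:set}

\subsection{Some heuristics}

As in~\cite{CK}, the frequencies are organized in \emph{families}. These are rectangles in which one diagonal joins two \emph{parents} and the other joins two \emph{children}. An infinite cascade has to overcome three obstacles.

\begin{itemize}
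\item A fixed energy at frequency $N$ has mass of order $N^{-2}$. The mass must therefore be split repeatedly, and a part of it must be \emph{deposited} at lower frequencies.
\item If $k$ non-interacting modes share the mass equally, then $H=2M^2-M^2/k$. So $H$ forbids a heteroclinic connection which simply doubles the number of modes. We will replace each mode by a hexagon, in such a way that the self-interactions cancel.
\item The family with parents $z,iz$ and children $(1+i)z,0$, which also appears in~\cite{CF}, raises the frequency with no loss of energy. However, it sends all the deposits to the same point. We will separate them by adding smaller vectors, called \emph{labels}, which must remain in the lattice forever.
\end{itemize}

\subsection{Blocks and families}

For $g=\alpha+i\beta$ define
\begin{equation}\label{eq:thetacw}
 \theta(g)=\frac{ig}{\overline g},\qquad c(g)=\frac{(1+i)\alpha}{\overline g},\qquad w(g)=-\frac{(1+i)\beta}{\overline g}.
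\end{equation}
Let
\[
 (g_1,\dots,g_6)=(2-3i,\ 5+i,\ 13+9i,\ 13-9i,\ 5+i,\ 5-i),\qquad g_{l+6}=g_l .
\]
The product of these six numbers is $84500(1-i)$ and the product of their real parts is $42250$. Hence
\begin{equation}\label{eq:cycle}
 \prod_{l=1}^6\theta(g_l)=i,\qquad \prod_{l=1}^6c(g_l)=-2(1+i).
\end{equation}
The first identity will remove the loss of energy, and the second will keep the labels in the lattice.

For $j\ge0$ and $1\le l\le6$ write $\theta_{j,l},c_{j,l},w_{j,l}$ for the values~\eqref{eq:thetacw} at $g_{j+l}$. Put $\rho_{0,l}=1$ and $\rho_{j+1,l}=c_{j,l}\rho_{j,l}$. Let $P$ be a large multiple of $48$ and let $L=2^{P/4}$. By~\eqref{eq:cycle},
\begin{equation}\label{eq:period}
 |\rho_{j,l}|\asymp2^{j/4},\qquad \rho_{j+P,l}=L\rho_{j,l},\qquad(1+i)^P=L^2 .
\end{equation}
The \emph{parameters} of the construction are $A,R_1,\dots,R_6\in\C$, $R_0\in\R$, and the complex numbers of modulus one $\omega_0,\omega_1,\omega_2$ and $v_{j,l}$, where $j\in\Z/P\Z$ and $1\le l\le6$.

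For $\nu\in\{\pm1\}^6$ let $[\nu]=\nu_1\cdots\nu_6$, and let $\nu^l$ be obtained from $\nu$ by changing the sign of $\nu_l$. A \emph{block} $Z$ with \emph{carrier} $k_0$ and \emph{labels} $k_1,\dots,k_6$ consists of the $64$ points
\[
 Z(\nu)=[\nu]k_0+\nu_1k_1+\dots+\nu_6k_6 .
\]
We use two operations on blocks.

\begin{itemize}
\item \emph{Rotation along $l$ by $u$}, where $|u|=1$. It multiplies $k_0$ and $k_l$ by $u$ and produces a block $Z'$. The segment from $Z'(\nu)$ to $Z'(\nu^l)$ is the segment from $Z(\nu)$ to $Z(\nu^l)$, rotated about its midpoint. So these four points form a rectangle. We declare it a family, with parents in $Z$.
\item \emph{Merging.} Two blocks $Z,Z'$ produce the blocks $\frac{1+i}2Z+\frac{1-i}2Z'$ and $\frac{1-i}2Z+\frac{1+i}2Z'$. For each $\nu$ the four points form a square. We declare it a family, with parents $Z(\nu),Z'(\nu)$. A direct computation shows that merging sends the pair $(1,\theta(g))$ to $(c(g),w(g))$, and the pair $(1,i)$ to $(1+i,0)$.
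\end{itemize}

The blocks of \emph{stage} $j\ge0$ are the following.

\begin{itemize}
\item $X_j$ has carrier $(1+i)^jA\prod_lv_{j,l}$ and labels $\rho_{j,l}v_{j,l}R_l$.
\item $Y_{j,1},\dots,Y_{j,6}$ are obtained from $X_j$ by successive rotations along $l=1,2,\dots,6$, by $v_{j+1,l}/v_{j,l}$.
\item $Y'_{j,1},\dots,Y'_{j,6}$ are obtained from $X_j$ by successive rotations along $l=6,5,\dots,1$, by $\theta_{j,l}v_{j+1,l}/v_{j,l}$.
\item The \emph{deposit} $W_j$ has carrier $0$ and labels $w_{j,l}\rho_{j,l}v_{j+1,l}R_l$.
\end{itemize}

The labels of $Y'_{j,6}$ are those of $Y_{j,6}$ multiplied by $\theta_{j,l}$. By~\eqref{eq:cycle}, its carrier is that of $Y_{j,6}$ multiplied by $i$. Therefore merging $Y_{j,6}$ and $Y'_{j,6}$ produces exactly $X_{j+1}$ and $W_j$:
\[
 X_j\ \longrightarrow\
 \begin{matrix}Y_{j,1}\to\dots\to Y_{j,6}\\[2pt] Y'_{j,1}\to\dots\to Y'_{j,6}\end{matrix}
 \ \longrightarrow\ X_{j+1},\ W_j .
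\]
From now on, ``family'' means one of the families in this diagram. Each point of $X_j$ is a parent in two of them. This is where the mass splits.

\subsection{The set $\Lambda$}

Let $\Lambda_0$ be the union of all these blocks. Put $V_h=R_0\omega_h$ and
\[
 \Lambda=\Lambda_0+\{\pm V_0,\pm V_1,\pm V_2\}.
\]
The \emph{name} of a point of $\Lambda$ consists of its block, its vector $\nu$ and its vertex $\pm V_h$ of the hexagon. Each block gives $384$ names.

\begin{theorem}\label{thm:set}
For every $\eta>0$ one can choose $P$ and the parameters, with $A\ne0$, so that the following properties hold.
\begin{enumerate}
\item[$\mathbf{\Lambda1}$:] $\Lambda\subset\Z[i]$, and points with different names are different.
\item[$\mathbf{\Lambda2}$:] The vertices of any right triangle in $\Lambda$ belong either to a family translated by one of the vectors $\pm V_h$, or to a rectangle $z+\{\pm V_h,\pm V_{h'}\}$ with $z\in\Lambda_0$ and $h\ne h'$.
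\item[$\mathbf{\Lambda3}$:] The points coming from $X_j$, $Y_{j,r}$ and $Y'_{j,r}$ have modulus $2^{j/2}|A|(1+O(\eta))$. Those coming from $W_j$ have modulus $O(\eta\,2^{j/4}|A|)$. The implied constants are absolute.
\end{enumerate}
\end{theorem}

The proof is given in Appendix~\ref{app:set}.

\section{The toy model system}\label{sec:toy}

\subsection{Reduction of the resonant system}

The degenerate rectangles contribute $2Ma_p-|a_p|^2a_p$ to~\eqref{eq:RS}, and each non-degenerate one is counted twice. By $\mathbf{\Lambda2}$, if $a$ is supported on $\Lambda$ then the right-hand side vanishes outside $\Lambda$.

Give $X_j$ the \emph{generation} number $7j$, give $Y_{j,r}$ and $Y'_{j,r}$ the number $7j+r$, and give $W_j$ the number $7j+7$. In every family the number of the children exceeds that of the parents by one. Put $\sigma_Z=1$ for the blocks $X,Y$ and $\sigma_Z=-1$ for the blocks $Y',W$. The \emph{type} of $z=Z(\nu)$ is $\sigma(z)=\sigma_Z[\nu]$. In every family the two parents have opposite types, and so do the two children.

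We look for solutions supported on $\Lambda$ of the form
\begin{equation}\label{eq:ansatz}
 a_{z\pm V_h}=e^{-2iMt}\,e^{-i\pi n(z)/4}\,e^{2\pi ih\chi(z)/3}\,\beta_z,\qquad \chi(z)=\frac{1-\sigma(z)}2,
\end{equation}
where $n(z)$ is the generation number of $z$. The first factor removes the term $2Ma_p$. The two rectangles of the hexagon through $p=z+V_h$ contribute
\[
 2\,\overline a_{z-V_h}\sum_{h'\ne h}a_{z+V_{h'}}a_{z-V_{h'}},
\]
which equals $4|\beta_z|^2a_p$ if $\chi(z)=0$ and $-2|\beta_z|^2a_p$ if $\chi(z)=1$. Adding $-|a_p|^2a_p$, we get $3\sigma(z)|\beta_z|^2a_p$. In a family the sum of $\chi$ over the parents equals its sum over the children, so the third factor in~\eqref{eq:ansatz} cancels from the equations. The second factor makes the couplings real. Thus~\eqref{eq:RS} becomes
\begin{equation}\label{eq:beta}
 \dot\beta_z=-3i\sigma(z)|\beta_z|^2\beta_z+2\beta_{\rm parent}\beta_{\rm parent'}\overline\beta_{\rm sibling}-2\sum\overline\beta_{\rm spouse}\beta_{\rm child}\beta_{\rm child'},
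\end{equation}
where the sum runs over the families in which $z$ is a parent, and the middle term is absent on $X_0$.

Next we attach one amplitude to each block. We let $\beta_{Z(\nu)}$ be this amplitude if $[\nu]=1$, and its complex conjugate if $[\nu]=-1$. The equations at the points with $[\nu]=-1$ are then the conjugates of those at the points with $[\nu]=1$. We take the following amplitudes:
\begin{itemize}
\item $b_{7j}$ for $X_j$, and $d_{7j+6}$ for $W_j$;
\item $b_ne^{-i\varphi_n}$ for $Y_{j,r}$ and $b_ne^{i\varphi_n}$ for $Y'_{j,r}$, where $n=7j+r$, $\dot\varphi_n=3|b_n|^2$ and $\varphi_n(0)=0$.
\end{itemize}
Substitution shows that~\eqref{eq:beta} holds as soon as $b,d$ solve the \emph{toy model system}
\begin{equation}\label{eq:toy}
\begin{aligned}
 \dot b_n&=-3i|b_n|^2b_n+2b_{n-1}^2\overline d_{n-1}-4|b_{n+1}|^2b_n,&& n=7j,\\
 \dot b_n&=2\left(|b_{n-1}|^2-|b_{n+1}|^2\right)b_n,&& n=7j+1,\dots,7j+5,\\
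 \dot b_n&=2|b_{n-1}|^2b_n-2\overline b_nb_{n+1}d_n,&& n=7j+6,\\
 \dot d_n&=3i|d_n|^2d_n+2b_n^2\overline b_{n+1},&& n=7j+6,
\end{aligned}
\end{equation}
with $b_{-1}=0$. We call the indices $7j+6$, $j\ge0$, \emph{merging}. All the others, including $-1$, are \emph{regular}.

System~\eqref{eq:toy} is locally Lipschitz on $\ell^2$ and preserves
\[
 \sum_{7\mid n}|b_n|^2+2\sum_{7\nmid n}|b_n|^2+\sum_n|d_n|^2=\frac M{384}.
\]
So it defines a continuous global flow on $\ell^2$. Only neighbours interact, and therefore, by Gronwall's lemma, each sum $\sum2^{kn}(|b_n|^2+|d_n|^2)$ with $k>0$ is locally bounded in time if it is finite at $t=0$.

\subsection{Energies and fluxes}

Define
\[
 \gamma_n=4\cdot2^{-\lceil n/7\rceil},\qquad x_n=2^{\lceil n/7\rceil}|b_n|^2,\qquad F_n=\sum_{m>n}x_m,\qquad G_n=\sum_{m\le n}x_m .
\]
By $\mathbf{\Lambda3}$, $x_n$ is essentially the energy of generation $n$, up to a fixed factor. We only consider initial conditions such that
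\begin{equation}\label{eq:data}
 b_n(0)>0,\qquad d_n(0)=b_{n+1}(0),\qquad\sum_nx_n(0)=1 .
\end{equation}
For a merging $n$, the quantity $|d_n|^2-|b_{n+1}|^2$ starts at zero and has derivative $8|b_{n+1}b_{n+2}|^2$. Hence $|b_{n+1}|\le|d_n|$. The equations then show that $d_n$ never vanishes, and neither does $b_n$ when $n-1$ is regular. So we may put
\[
\begin{array}{lll}
 y_n=x_{n+1},&q_n=1,&\text{for regular }n,\\[3pt]
 y_n=2^{\lceil n/7\rceil}|d_n|^2,&q_n=\re\zeta_n,\quad\zeta_n=\dfrac{b_n^2}{|b_n|^2}\dfrac{\overline b_{n+1}}{d_n},&\text{for merging }n.
\end{array}
\]
In both cases~\eqref{eq:toy} gives
\begin{equation}\label{eq:flux}
 \dot x_n=J_{n-1}-J_n,\qquad \dot F_n=J_n,\qquad J_n=\gamma_nq_nx_ny_n,\qquad J_{-1}=0 .
\end{equation}
In particular $F_n+G_n=1$, and \emph{$G_n$ is non-increasing when $n$ is regular}. Away from the merging indices, \eqref{eq:flux} is a Volterra lattice~\cite{KM} with variable coefficients.

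For a merging $n$ we have $\gamma_{n-1}=\gamma_n=\gamma_{n+1}=2\gamma_{n+2}$ and $\dot y_n=J_n$. Therefore $y_n-x_{n+1}=F_{n+1}(t)-F_{n+1}(0)$ lies in $[0,F_{n+1}]$. Since $|\zeta_n|^2=x_{n+1}/y_n$, for every $n$ we obtain
\begin{equation}\label{eq:order}
 x_{n+1}\le y_n\le F_n,\qquad|q_n|\le1,\qquad|q_n|y_n\le\sqrt{x_{n+1}} .
\end{equation}
From~\eqref{eq:flux} and~\eqref{eq:order} it follows that
\begin{align}
 \left|\dot y_n/y_n-\gamma_nq_nx_n\right|&\le\gamma_nF_{n+1}&&\text{for every }n,\label{eq:logy}\\
 \dot x_n/x_n&=\gamma_{n-1}x_{n-1}-\gamma_nq_ny_n&&\text{if $n-1$ is regular.}\label{eq:logx}
\end{align}

\begin{lemma}\label{lem:phase}
For every merging $n$ and every $t\ge0$,
\[
 |\zeta_n(t)-1|\le2\gamma_n\int_0^t\exp\Big(\gamma_n\int_{t'}^tF_n\Big)F_{n+1}(t')\,dt' .
\]
\end{lemma}

\pf By~\eqref{eq:toy}, the argument of $b_n^2$ has derivative $4|d_n|^2\im\zeta_n$. Differentiating also $\overline b_{n+1}/d_n$, we find
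\[
 \gamma_n^{-1}\dot\zeta_n=\frac{x_n}2(1-\zeta_n^2)+\Big(iy_n\im\zeta_n-\frac{3i}4(y_n-x_{n+1})-\frac{x_{n+2}}2\Big)\zeta_n .
\]
The first term does not increase $|\zeta_n-1|$, because $\re(1+\zeta_n)\ge0$. The second has modulus at most $F_n|\zeta_n-1|+2F_{n+1}$. Since $\zeta_n(0)=1$, Gronwall's lemma gives the assertion.
\qed

\subsection{The heteroclinic chain}

This subsection explains the geometry behind the estimates, and the proofs do not depend on it. Let $\mathcal T_n$ be the invariant torus of~\eqref{eq:toy} on which $x_n=1$, the other $x_m$ vanish, and the deposits $d_m$ are full ($y_m=1$) for $m<n$ and empty for $m\ge n$. There is a heteroclinic connection from $\mathcal T_n$ to $\mathcal T_{n+1}$, on which
\[
 q_n=1,\qquad y_n=x_{n+1}=1-x_n,\qquad\dot y_n=\gamma_ny_n(1-y_n).
\]
It is not transversal, since both invariant manifolds lie in the subspace where all later generations vanish. The modes which vanish on a connection decouple in its variational equations, either singly or in pairs $(b_{m+1},d_m)$. This is the block diagonal dynamics of~\cite{DZ}, and~\eqref{eq:logy} is its nonlinear counterpart: the \emph{seed} $y_n$ hardly changes until the energy reaches generation $n$.

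\section{Enclosures of the solutions along the chain}\label{sec:encl}

\subsection{The initial conditions and their sizes}

Fix a sequence $(T_n)$ such that
\begin{equation}\label{eq:T}
 T_0\ge K,\qquad T_n+1\le T_{n+1}\le2T_n ,
\end{equation}
where $K$ is a large constant. Consider the compact box
\[
 \mathcal Q=\prod_{n\ge0}[0.9\,T_n,\ 1.1\,T_n].
\]
To $\tau\in\mathcal Q$ we associate the initial condition~\eqref{eq:data} with $x_{n+1}(0)=y_n(0)=e^{-\tau_n}$ for $n\ge0$. Given a small $\delta>0$, let $t_n$ be the first time at which $F_n=\delta$, and put
\[
 t_{-1}=0,\qquad s_n=\gamma_n(t_n-t_{n-1}).
\]

Near $\mathcal T_n$ the seed $y_n$ grows at rate $\gamma_n$, so we expect $s_n\approx\tau_n$. When $n-1$ is merging there is a second unstable direction, measured by $\zeta_{n-1}-1$, which could send the energy backwards. It has the same rate, and we have no parameter to control it. As is done in~\cite{DZ} with the variable $x_-$, we treat it as an entry direction. It starts so small that $x_{n-1}$ decays during more than half of the passage, and $x_{n-1}$ has no time to recover.

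\subsection{The estimates}

\begin{theorem}\label{thm:encl}
For every sufficiently small $\delta>0$ there is $K$ such that, for every sequence~\eqref{eq:T}, every $\tau\in\mathcal Q$ and every $n\ge0$, the following hold.
\begin{enumerate}
\item[(a)] $t_n<\infty$, $\dot F_n(t_n)>0$ and $|s_n-\tau_n|\le T_n/20$.
\item[(b)] $y_m(t)\le e^{-0.8T_m}$ for $m>n$ and $0\le t\le t_n$.
\item[(c)] $G_{n-1}(t)\le\delta$ for $t\ge t_n$.
\end{enumerate}
\end{theorem}

\pf The constants in $O(\cdot)$ are absolute. We first take $\delta$ small and then $K$ large in terms of $\delta$. In particular $F_0(0)<\delta$, and $\ell_n:=\sum_{k=1}^ne^{-T_k/30}\le\delta/2$ for all $n$. We prove (a) and (b) by induction on $n$, together with
\begin{equation}\label{eq:ind}
 G_{n-1}(t_n)\le\ell_n,\qquad\text{and}\quad x_{n-1}(t_n)\le e^{-T_n/8}\ \text{ if $n-1$ is merging.}
\end{equation}
Assume these statements for all smaller indices. Write $T=T_n$ and $\gamma=\gamma_n$, and use the local time $s=\gamma(t-t_{n-1})$, with $s_+=\max(s,0)$. Since $F_n\le F_{n-1}$, we have $t_n\ge t_{n-1}$. Let
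\[
 s^*=\min(s_n,\,1.2\,T),
\]
and let $t^*$ be the corresponding time. As $\gamma_n/\gamma_k\le2^{-\lfloor(n-k)/7\rfloor}$ and $s_k\le1.2\,T$ for $k<n$, we have $\gamma t^*\le14\cdot1.2\,T\le17\,T$.

\medskip\noindent\emph{Step 1: the future modes.}
On $[0,t^*]$ we have $F_n\le\delta$. For $m>n$, \eqref{eq:logy} gives $|\log y_m+\tau_m|\le34\,\delta T$, so $y_m\le e^{-0.85T_m}$. Summing over $m>n$ with the help of~\eqref{eq:order} and~\eqref{eq:T},
\begin{equation}\label{eq:far}
 F_{n+1}\le e^{-0.8T}\qquad\text{on }[0,t^*].
\end{equation}
On $[0,t_{n-1}]$ the same argument gives $\log y_n=-\tau_n+O(\delta T)$. Afterwards $\frac d{ds}\log y_n\le1+\delta$. Therefore
\begin{equation}\label{eq:next}
 F_n\le y_n+F_{n+1}\le2e^{-0.8T+s_+}\qquad\text{on }[0,t^*].
\end{equation}
In particular $s^*\ge0.7\,T$.

\medskip\noindent\emph{Step 2: the phases.}
If $n$ is merging, Lemma~\ref{lem:phase} and~\eqref{eq:far} give $|\zeta_n-1|\le34\,Te^{17\delta T-0.8T}\le\delta$ on $[0,t^*]$.

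If $n-1$ is merging, then $\gamma_{n-1}=\gamma$. We have $F_{n-1}\le\delta$ before $t_{n-1}$ and $F_{n-1}\le1$ afterwards. So Lemma~\ref{lem:phase} and~\eqref{eq:next} give $|\zeta_{n-1}-1|\le68\,Te^{17\delta T-0.8T+s}$ for $0\le s\le s^*$. Hence, in all cases,
\begin{equation}\label{eq:q}
 q_n\ge1-\delta\ \text{ for }0\le s\le s^*,\qquad q_{n-1}\ge1-\delta\ \text{ for }0\le s\le0.7\,T .
\end{equation}

In Steps 3 and 4 we assume $n\ge1$. We put $\bar s=4/\delta^2$, which is at most $\delta T$.

\medskip\noindent\emph{Step 3: the transition from $n-1$ to $n$.}
We first check that $G_{n-2}\le\delta$ for $0\le s\le\bar s$. If $n-2$ is regular, monotonicity and~\eqref{eq:ind} give $G_{n-2}\le\ell_{n-1}$ for all $s\ge0$. If $n-2$ is merging, they give $G_{n-3}\le\ell_{n-2}$ for all $s\ge0$. In this case $\gamma_{n-3}=\gamma_{n-2}=2\gamma$, so by~\eqref{eq:logx}, \eqref{eq:order} and~\eqref{eq:ind},
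\begin{equation}\label{eq:back}
 \frac d{ds}\log x_{n-2}\le2\left(\delta+\sqrt{x_{n-1}}\right),\qquad x_{n-2}(t_{n-1})\le e^{-T_{n-1}/8}\le e^{-T/16}.
\end{equation}
Thus $x_{n-2}\le\delta/2$ for $0\le s\le\bar s$, and the claim follows.

On this interval $x_{n-1}\ge1-\delta-F_{n-1}$. By~\eqref{eq:next} we also have $y_{n-1}\ge x_n\ge F_{n-1}-\delta/2$. By~\eqref{eq:flux} and~\eqref{eq:q}, $F_{n-1}$ is non-decreasing there, and $\frac d{ds}F_{n-1}\ge\delta^2/4$ as long as $F_{n-1}\le1-2\delta$. We conclude that $G_{n-1}\le2\delta$ at $s=\bar s$.

\medskip\noindent\emph{Step 4: the energy does not go back.}
We claim that
\begin{equation}\label{eq:stay}
 G_{n-1}\le2\delta,\quad\text{and hence}\quad x_n\ge1-3\delta,\qquad\text{for }\bar s\le s\le s^* .
\end{equation}
If $n-1$ is regular, this follows from monotonicity. Let $n-1$ be merging. Then $n-2$ is regular, so $G_{n-2}\le\delta/2$. By~\eqref{eq:q}, $G_{n-1}$ does not increase up to $s=0.7\,T$, which proves~\eqref{eq:stay} on $[\bar s,0.7\,T]$. On that interval~\eqref{eq:logx} gives
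\[
 \frac d{ds}\log x_{n-1}\le\delta-(1-\delta)(1-3\delta)\le-1+5\delta ,
\]
and afterwards it gives $\frac d{ds}\log x_{n-1}\le1+\delta$. Therefore, for $0.7\,T\le s\le s^*$,
\begin{equation}\label{eq:decay}
 \log x_{n-1}\le-(1-5\delta)(0.7\,T-\bar s)+(1+\delta)\,0.5\,T\le-T/8 .
\end{equation}
This completes the proof of~\eqref{eq:stay}. Note that~\eqref{eq:stay} also holds for $n=0$, since $G_{-1}=0$.

\medskip\noindent\emph{Step 5: the exit.}
By~\eqref{eq:logy}, \eqref{eq:q} and~\eqref{eq:stay}, we have $\frac d{ds}\log y_n=1+O(\delta)$ on $[\bar s,s^*]$. On $[0,\bar s]$ this derivative is $O(1)$. Together with Step~1, this gives
\[
 \log y_n(t^*)=-\tau_n+s^*+O(\delta T).
\]
Since $y_n(t^*)\le\delta$ and $\tau_n\le1.1\,T$, we must have $s^*<1.2\,T$. Hence $t^*=t_n$, and Step~1 gives (b). At $t_n$ we have $\delta\ge y_n\ge\delta-F_{n+1}\ge\delta/2$. So $s_n=\tau_n+O(\delta T)$ and $J_n(t_n)>0$, which proves (a).

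\medskip\noindent\emph{Step 6: what is left behind.}
It remains to prove~\eqref{eq:ind} for $n\ge1$. There are three cases.
\begin{itemize}
\item $n-1$ is merging. Then~\eqref{eq:ind} follows from~\eqref{eq:decay} and $G_{n-2}\le\ell_{n-1}$.
\item $n-1$ and $n-2$ are regular. By~\eqref{eq:logx} and~\eqref{eq:stay}, $\frac d{ds}\log x_{n-1}\le-1+5\delta$ for $s\ge\bar s$. Thus $x_{n-1}(t_n)\le e^{-T/2}$, and again $G_{n-2}\le\ell_{n-1}$.
\item $n-2$ is merging. By~\eqref{eq:back} and~\eqref{eq:stay},
\begin{equation}\label{eq:left}
 \log x_{n-2}\le-T/16+O(\sqrt\delta\,T)\le-T/20\qquad\text{on }[t_{n-1},t_n].
\end{equation}
For $s\ge\bar s$, \eqref{eq:flux} gives $\frac d{ds}x_{n-1}\le2\left(x_{n-2}-(1-3\delta)x_{n-1}\right)$. Hence $x_{n-1}(t_n)\le3e^{-T/20}$, and $G_{n-1}(t_n)\le\ell_{n-2}+4e^{-T/20}\le\ell_n$.
\end{itemize}
This closes the induction.

Finally we prove (c). If $n-1$ is regular, it follows from~\eqref{eq:ind} and monotonicity. Let $n-1$ be merging. On $[t_n,t_{n+1}]$, estimate~\eqref{eq:left} for the index $n+1$ gives $G_{n-1}\le\ell_{n-1}+e^{-T_{n+1}/20}\le\delta$. For $t\ge t_{n+1}$ we have $G_{n-1}\le G_n\le\ell_{n+1}$.
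\qed

\section{Dropping dimensions along an infinite chain}\label{sec:drop}

In the language of covering relations~\cite{ZG,DZ}, every direction of $\mathcal Q$ is an exit direction. The $n$-th transition consumes the direction $\tau_n$: on one of the corresponding faces the orbit leaves $\mathcal T_n$ too early, and on the other too late. Infinitely many directions remain after each transition, so the process never stops.

In this product situation the topological theorem of~\cite{DZ} can be replaced by the Poincar\'e--Miranda theorem~\cite{Ku}. It states that a continuous map from a box of $\R^k$ to $\R^k$ has a zero if, for each $n$, its $n$-th component is negative on the lower $n$-th face and positive on the upper one.

\begin{theorem}\label{thm:shadow}
Let $\delta$, $K$ and $(T_n)$ be as in Theorem~\ref{thm:encl}. There is $\tau\in\mathcal Q$ such that
\[
 t_n=\sum_{k=0}^n\frac{T_k}{\gamma_k}\asymp2^{n/7}T_n\qquad\text{for all }n\ge0 .
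\]
For $t\in[t_{n-1},t_n]$ the corresponding solution satisfies
\begin{equation}\label{eq:shadow}
 x_{n-1}+x_n\ge1-2\delta,\qquad x_{m+1}\le y_m\le e^{-0.8T_m}\quad\text{for }m>n .
\end{equation}
\end{theorem}

\pf The initial condition depends continuously in $\ell^2$ on $\tau\in\mathcal Q$, where $\mathcal Q$ has the product topology. The function $F_n=1-G_n$ involves finitely many modes, and it first reaches $\delta$ with positive derivative. Hence each $t_n$, and each $s_n$, is continuous on $\mathcal Q$.

By Theorem~\ref{thm:encl}(a), $s_n-T_n$ is negative on the face $\tau_n=0.9\,T_n$ and positive on the face $\tau_n=1.1\,T_n$, whatever the other coordinates are. Fix the coordinates $\tau_n$ with $n>k$ and apply the Poincar\'e--Miranda theorem to the remaining ones. It shows that the compact set
\[
 \mathcal Q_k=\{\tau\in\mathcal Q:\ s_n(\tau)=T_n\text{ for }0\le n\le k\}
\]
is not empty. These sets decrease, so they have a common point. Estimates~\eqref{eq:shadow} follow from (b), (c) and $F_n\le\delta$.
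\qed

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $\eta$ and $\delta$ small in terms of $\varepsilon$, take $\Lambda$ from Theorem~\ref{thm:set}, and take $T_n=(n+K)^2$. Let $a$ be the solution of~\eqref{eq:RS} given by~\eqref{eq:ansatz} and Theorem~\ref{thm:shadow}. Since $T_n/n\to\infty$, it is smooth.

Put $j=\lfloor n/7\rfloor$. Deposits aside, generation $n$ has mass $384\cdot2^{-j}x_n$. By $\mathbf{\Lambda3}$ its frequencies are $\asymp2^{n/14}$ and its energy is $384|A|^2(1+O(\eta))x_n$. The deposit $W_j$ has mass $384\cdot2^{-j-1}y_{7j+6}$ with $y_{7j+6}\le1$, so its energy is $O(\eta^2|A|^22^{-j/2})$. Hence
\[
 E=384|A|^2(1+O(\eta)).
\]
Let $t\in[t_{n-1},t_n]$. Then $1+t\asymp(n+1)^22^{n/7}$, so $N(t)\asymp2^{n/14}$. By~\eqref{eq:shadow}, generations $n-1$ and $n$ carry an energy of at least $(1-2\delta-O(\eta))E$. This proves~\eqref{eq:main}, and also the lower bound for $\|a(t)\|_{h^s}$.

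The contribution of generation $m$ to $\|a\|_{h^s}^2$ is at most a constant times $2^{(s-1)m/7}x_m$. That of the deposit $d_m$ is at most a constant times $2^{(s-1)m/7}2^{-m/14}y_m$. The terms with $m\le n+1$ add up to $O(2^{(s-1)n/7})$, because $\sum x_m=1$ and $y_m\le1$. The others add up to $O(1)$ by~\eqref{eq:shadow}. This is the upper bound. The bound in $\ell^1$ follows from $|b_m|,|d_m|\le2^{-m/14}$.

For the analytic version take $T_n=K2^{n/14}$, which satisfies~\eqref{eq:T} when $K\ge20$. Now $1+t\asymp2^{3n/14}$ on $[t_{n-1},t_n]$, and the argument above is unchanged. The initial amplitudes $b_{n+1}(0)$ and $d_n(0)$ are at most $\exp(-0.45K2^{n/14})$, and their frequencies are $O(2^{n/14})$. So $a_p(0)$ decays exponentially in $|p|$.
\qed

\subsection{Proof of Theorem~\ref{thm:sharp}}

Suppose that no such $R$ exists. Then there are times $t_k$ with $\sum_{|p|\le k}|p|^2|a_p(t_k)|^2\le1/k$, and therefore
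\[
 \sum_p|p||a_p(t_k)|^2\le\frac{1+E}k\to0 .
\]
By the embedding $H^{1/2}(\T^2)\subset L^4(\T^2)$ and the conservation laws, $H=\lim|a_0(t_k)|^4=M^2$.

Let $v=\sum a_p(0)e^{i(p\cdot\mathbf y-|p|^2t)}$. The mean of $|v|^4$ is then the square of the mean of $|v|^2$, so $|v|$ is constant. Write locally $v=\sqrt Me^{i\psi}$. The linear Schr\"odinger equation gives $\Delta\psi=0$. Thus the periodic vector field $\nabla\psi$ is harmonic, and so it is constant in $\mathbf y$. It follows that $a(0)$ is supported on a single frequency $p$. Then all the energy stays at $p$ for all time, which is a contradiction.
\qed

\subsection{Proof of Theorem~\ref{thm:guide}}

We use the modified wave operator of~\cite[Theorem~1.2]{HPTV}, which reads as follows. Let $m\ge30$. There is a norm $S^+$, finite on Schwartz functions on $\R\times\T^2$, with this property. Suppose that $\|\Phi(0)\|_{S^+}$ is small enough, and that the Fourier transform $\widehat\Phi(t,\xi,\cdot)$ solves~\eqref{eq:RS} for each $\xi\in\R$. Then~\eqref{eq:NLS} has a solution $U\in C((0,\infty);H^m)$ such that
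\begin{equation}\label{eq:wave}
 \|U(t)-e^{it\Delta}\Phi(\pi\log t)\|_{H^m}\to0\qquad\text{as }t\to\infty .
\end{equation}

Let $a$ be given by Theorem~\ref{thm:main} for $\varepsilon'=\varepsilon/4$. Choose $r>0$ with $r^2M\le\varepsilon'E$. Choose a smooth function $0\le\phi\le1$, supported in $[-r,r]$ and equal to $1$ for $|\xi|\le(1-\varepsilon')r$. Put
\[
 \widehat\Phi(t,\xi,p)=\lambda\phi(\xi)\,a_p\big(\lambda^2\phi(\xi)^2t\big).
\]
This solves~\eqref{eq:RS} for each $\xi$, and $\Phi(0)$ is a Schwartz function. For small $\lambda$ it is small in $S^+$ and in $L^2$, and we obtain $U$. By~\eqref{eq:wave} and the conservation of mass, $\|U\|_{L^2}=\|\Phi(0)\|_{L^2}$.

Up to a fixed normalization factor, $\|\nabla\Phi(t)\|_{L^2}^2$ is the positive constant
\[
 \lambda^2\int\phi^2\,(\xi^2M+E)\,d\xi\le2r\lambda^2(1+\varepsilon')E .
\]
By~\eqref{eq:main}, the frequencies with $\phi(\xi)=1$ and $p\in\mathcal S_C(\lambda^2t)$ contribute at least $2r\lambda^2(1-\varepsilon')^2E$ to it. The ratio of these two numbers is at least $1-3\varepsilon'$. Since $N(\pi\lambda^2\log t)\asymp N(\log t)$, the first inequality of the theorem follows from~\eqref{eq:wave} after enlarging $C$.

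Finally $\|\Phi(t)\|_{H^s}\asymp N(t)^{s-1}$. The lower bound comes from the interval where $\phi=1$, and the upper bound from the monotonicity of $N$. The remaining assertions follow from~\eqref{eq:wave}.
\qed

\subsection{Proof of Theorem~\ref{thm:torus}}

This is the standard resonant approximation in $\ell^1$, as in~\cite{CK,CF}. Write $u=\mu\sum f_p(t)e^{i(p\cdot\mathbf y-|p|^2t)}$. Then
\[
 i\dot f_p=\mu^2\sum_{p_1-p_2+p_3=p}e^{i\Omega t}f_{p_1}\overline f_{p_2}f_{p_3},\qquad\Omega=|p|^2-|p_1|^2+|p_2|^2-|p_3|^2\in\Z .
\]
The function $\tilde a(t)=a(\mu^2t)$ solves the same equation without the terms with $\Omega\ne0$. It is bounded in $\ell^1$ and its derivative is $O(\mu^2)$ in $\ell^1$. After an integration by parts, the integral over $[0,t]$ of the missing terms is $O(\mu^2(1+\mu^2t))$ in $\ell^1$. As long as $\|f-\tilde a\|_{\ell^1}\le1$, Gronwall's lemma gives
\[
 \|f(t)-\tilde a(t)\|_{\ell^1}\le C'\mu^2(1+\mu^2t)e^{C'\mu^2t}.
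\]
This is at most $\mu$ for $\mu^2t\le c_0\log(1/\mu)$, if $c_0=1/(2C')$ and $\mu$ is small.

For these times $|p|=O(\log(1/\mu))$ on $\mathcal S_C(\mu^2t)$. So~\eqref{eq:main} gives $\sum_{\mathcal S_C(\mu^2t)}|p|^2|f_p|^2\ge(1-\varepsilon)E-o(1)$ as $\mu\to0$. On the other hand, the conservation of the Hamiltonian of~\eqref{eq:NLS} gives $\sum|p|^2|f_p|^2\le E+O(\mu^2)$.
\qed

\appendix

\section{Proof of Theorem~\ref{thm:set}}\label{app:set}

We regard each named point as a function of the parameters. We first determine which triples form a right angle \emph{identically}. Then we choose parameters for which none of the infinitely many other triples does.

\subsection{Right angles in one label}

\begin{lemma}\label{lem:plane}
Let $g=\alpha+i\beta$ be one of $g_1,\dots,g_6$, and let $S(g)=\{\pm1,\pm\theta,\pm c,\pm w\}$, with $\theta,c,w$ as in~\eqref{eq:thetacw}. If $L$ is large, the points $L^kx$ with $k\in\Z$ and $x\in S(g)$ are distinct. Any right triangle formed by them is contained in a square $\pm L^k\{1,\theta,c,w\}$ or in a rectangle $L^k\{\pm1,\pm\theta\}$. The sides of the latter have ratio $|\alpha+\beta|:|\alpha-\beta|$.
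\end{lemma}

\pf Multiply by $\overline g$ and put $a=\alpha$, $b=-\beta$. The points $1,\theta,c,w$ become $(a,b),(b,a),(a,a),(b,b)$. For our six values of $g$,
\begin{equation}\label{eq:ab}
 ab(a-b)(a+b)(a+3b)(3a+b)\ne0 .
\end{equation}
So the eight points are distinct and nonzero, which gives the first assertion. The last assertion is immediate.

Consider first a triangle with all its vertices in $S=S(g)$. By symmetry we may place the right angle at $(a,a)$ or at $(a,b)$. Seen from $(a,a)$, the other points lie in the directions
\[
 (0,1),\quad(1,0),\quad(1,1),\quad(2a,a+b),\quad(a+b,2a).
\]
By~\eqref{eq:ab} only the first two are orthogonal, and they correspond to the square. Seen from $(a,b)$, the directions are
\[
 (0,1),\quad(1,0),\quad(1,-1),\quad(1,1),\quad(a,b),\quad(2a,a+b),\quad(a+b,2b).
\]
The scalar products among the last three are $2a^2+ab+b^2$, $a^2+ab+2b^2$ and $2(a+b)^2$. Their products with the first four are nonzero multiples of factors of~\eqref{eq:ab}. So the only orthogonal pairs are $(0,1),(1,0)$, which gives the square, and $(1,-1),(1,1)$, which gives the rectangle.

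In both lists, the direction of the point itself is orthogonal to no direction of the list. Moreover, the scalar product of two points of $S$ is, up to sign, one of $a^2+b^2$, $2a^2$, $2b^2$, $2ab$, $a(a+b)$, $b(a+b)$. Thus
\begin{equation}\label{eq:nonorth}
 x\cdot y\ne0,\qquad x\cdot(y-x)\ne0\qquad\text{for distinct }x,y\in S .
\end{equation}

Now let $x,y,z$ be distinct points which do not all have the same scale $L^k$, and put $D=(y-x)\cdot(z-x)$. Normalize the largest scale to $1$, so that the points of lower scale are $O(1/L)$. We show that $D\ne0$. Up to exchanging $y$ and $z$, there are three cases.
\begin{itemize}
\item $x\in S$ and $z$ is lower. Then $D=-x\cdot(y-x)+O(1/L)$ if $y\in S$, and $D=|x|^2+O(1/L)$ otherwise.
\item $x$ is lower and $y,z\in S$. Then $D=y\cdot z+O(1/L)$.
\item $x,z$ are lower and $y\in S$. Let $L^{-k}$ be the larger of the scales of $x$ and $z$. If their scales differ, then $L^kD=y\cdot x'+O(1/L)$ for some $x'\in S$. Otherwise $x=L^{-k}x'$ and $z=L^{-k}z'$ with $x',z'\in S$, and
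\[
 L^kD=y\cdot(z'-x')-L^{-k}x'\cdot(z'-x').
\]
The first term dominates unless it vanishes, and the second never vanishes.
\end{itemize}
In all cases $D\ne0$ for large $L$, by~\eqref{eq:nonorth} and the finiteness of $S$.
\qed

We fix $P$ so large that Lemma~\ref{lem:plane} applies to all six values of $g$.

\subsection{Right angles that hold identically}

In this subsection we set $A=0$. This is enough, since an identity in all the parameters holds in particular for $A=0$.

\begin{lemma}\label{lem:base}
Points of $\Lambda_0$ with different names are different functions of the parameters. If three of them satisfy $(z'-z)\cdot(z''-z)\equiv0$, they belong to a family.
\end{lemma}

\pf Write $z=\sum\lambda_lR_l$. For a point of stage $j$, the \emph{value} $\lambda_l$ is $\nu_l$ times a number of one of four \emph{kinds}:
\[
 \mathsf o:\ \rho_{j,l}v_{j,l},\qquad\mathsf n:\ \rho_{j,l}v_{j+1,l},\qquad\mathsf t:\ \theta_{j,l}\rho_{j,l}v_{j+1,l},\qquad\mathsf w:\ w_{j,l}\rho_{j,l}v_{j+1,l}.
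\]
The blocks $X_j$, $Y_{j,r}$, $Y'_{j,r}$ and $W_j$ have the patterns of kinds $\mathsf o^6$, $\mathsf n^r\mathsf o^{6-r}$, $\mathsf o^{6-r}\mathsf t^r$ and $\mathsf w^6$, respectively.

The \emph{class} of a value is the index $m\in\Z/P\Z$ of its phase $v_{m,l}$. By~\eqref{eq:period}, for $0\le j<P$ the values of class $j+1$ lie in
\begin{equation}\label{eq:class}
 \rho_{j,l}v_{j+1,l}\bigcup_kL^kS(g_{j+l}).
\end{equation}
Here $L^k$, $L^k\theta$ and $L^kw$ correspond to the kinds $\mathsf n,\mathsf t,\mathsf w$ of stage $j+kP$, and $L^kc$ to the kind $\mathsf o$ of stage $j+kP+1$. By Lemma~\ref{lem:plane}, a single value determines the stage, the kind and the sign $\nu_l$. The six kinds determine the block. This proves the first assertion.

Suppose now that $(z'-z)\cdot(z''-z)\equiv0$. Fix generic phases, for which different values are different numbers. The quotient $(z'-z)/(z''-z)$ is then a nonzero meromorphic function of $(R_1,\dots,R_6)$ with purely imaginary values. So it is a constant $i\kappa$, where $\kappa\ne0$ is real and may depend on the phases. Thus
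\[
 \lambda_l'-\lambda_l=i\kappa(\lambda_l''-\lambda_l)\qquad\text{for all }l .
\]
For each $l$, either the three values coincide, or they form a right triangle for generic phases. In the second case we call $l$ \emph{active}. At least one $l$ is active.

\medskip\noindent\emph{Case 1: for some $l$ the three values are not all in the same class.}
This $l$ is active, and one of the values is alone in its class. Such a value can be multiplied by an arbitrary phase without moving the other two. If it were $\lambda'_l$, we would get $\lambda''_l=\lambda_l$, which is false. The same applies to $\lambda_l''$. So it is $\lambda_l$, and varying its phase in
\[
 \lambda'_l\cdot\lambda''_l+|\lambda_l|^2-\lambda_l\cdot(\lambda'_l+\lambda''_l)=0
\]
gives $\lambda''_l=-\lambda'_l$. Then $\kappa$ is a non-constant function of the phases $v_{m,l}$. Any other active index $l'$ would express $\kappa$ in terms of the phases $v_{m,l'}$ alone. Hence $l$ is the only active index.

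It follows that $z'=Z(\nu)$ and $z''=Z(\nu^l)$ for some block $Z$. The point $z$ has the same signs outside position $l$, and it lies in a block of the same stage whose pattern differs from that of $Z$ exactly in position $l$. The patterns of $Y_{j,r}$ and $Y'_{j,r'}$ differ in positions $1$ and $6$, and that of $W_j$ differs from the others everywhere. So the two blocks are consecutive and related by a rotation along $l$. The three points belong to a family.

\medskip\noindent\emph{Case 2: for every $l$ the three values are in the same class.}
For $1\le r\le5$, the classes of the six values of $Y_{j,r}$ are $j+1$ ($r$ times) followed by $j$. Those of $Y'_{j,r}$ are $j$ followed by $j+1$ ($r$ times). Since $P>2$, such a sequence determines the block up to adding a multiple of $P$ to $j$. If one of our points were in such a block, the three values would be real multiples of each other for every $l$, and no $l$ would be active.

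So the three points lie in blocks $Y_{j+kP,6}$, $Y'_{j+kP,6}$, $X_{j+kP+1}$ or $W_{j+kP}$, with the same $j$, and we can apply Lemma~\ref{lem:plane} in~\eqref{eq:class}. Among these blocks, a single value determines the block. The three points are not in one block, since their values would then be collinear. Hence every $l$ is active.

If two of the points were in the same block, then for every $l$ the triangle would lie in a rectangle $L^k\{\pm1,\pm\theta\}$, up to the factor in~\eqref{eq:class}. The index with $g=2-3i$ would give $|\kappa|\in\{5,1/5\}$, and an index with $g=5+i$ would give $|\kappa|\in\{3/2,2/3\}$. This is impossible. So the three blocks are different, and for every $l$ the triangle lies in a square $\pm L^k\{1,\theta,c,w\}$. The three points thus have the same $k$ and the same $\nu$. They belong to a merging family.
\qed

\begin{lemma}\label{lem:hex}
Points of $\Lambda$ with different names are different functions of the parameters. If three of them form a right angle identically, they belong to one of the rectangles listed in $\mathbf{\Lambda2}$.
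\end{lemma}

\pf The first assertion follows from Lemma~\ref{lem:base}, because the hexagon has its own parameters. Let the three points be $z+V$, $z'+V'$ and $z''+V''$, with the right angle at the first. The terms of degrees one and two in $R_0$ give
\[
 (z'-z)\cdot(V''-V)+(z''-z)\cdot(V'-V)\equiv0,\qquad(V'-V)\cdot(V''-V)\equiv0 .
\]
If $V=V'=V''$, we apply Lemma~\ref{lem:base}. If $V=V'\ne V''$, we multiply all the $\omega_h$ by a common phase in the first identity and find $z'=z$. This is excluded, since the points are different. The case $V=V''\ne V'$ is symmetric.

Suppose finally that $V'\ne V$ and $V''\ne V$. By the second identity, the three vectors do not all have the same index $h$. The argument of Case~1 above then shows that $V''=-V'$ and that $V$ has a different index. The first identity becomes
\[
 V'\cdot(z''-z')-V\cdot(z'+z''-2z)\equiv0 .
\]
As $V$ and $V'$ have independent phases, $z=z'=z''$.
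\qed

\subsection{The choice of the parameters}

The parameters range over a connected real analytic manifold $\mathcal P$. By~\eqref{eq:period}, every point of $\Lambda$ has the form
\begin{equation}\label{eq:form}
 L^{2k}f+L^kf'+f'',\qquad k\ge0,
\end{equation}
where $f,f',f''$ belong to a finite list of analytic functions on $\mathcal P$. Therefore there is a finite set $\mathcal F$ of real analytic functions with the following property. Each function $|p'-p|^2$ and $(p'-p)\cdot(p''-p)$, with $p,p',p''\in\Lambda$, is a sum of at most $36$ terms $L^e\phi$, with $e\in\Z$ and $\phi\in\mathcal F$. Let $\mathcal G$ be the set of all such sums that are not identically zero.

\begin{lemma}\label{lem:open}
The set of points of $\mathcal P$ at which no element of $\mathcal G$ vanishes is open and dense.
\end{lemma}

\pf The set $\mathcal G$ is countable, and each of its elements vanishes on a set of measure zero. This gives the density.

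Now let $\pi_k\to\pi$ in $\mathcal P$ and $\psi_k(\pi_k)=0$, with $\psi_k=\sum_iL^{e_{k,i}}\phi_{k,i}\in\mathcal G$. Along a subsequence, the number of terms and the functions $\phi_{k,i}$ do not depend on $k$, and each difference $e_{k,i}-e_{k,i'}$ is constant or tends to $\pm\infty$. Group together the terms whose exponents have constant differences. Then
\[
 \psi_k=\sum_\iota L^{e'_{k,\iota}}h_\iota ,
\]
where the functions $h_\iota$ do not depend on $k$ and the exponents move apart. Discard those $h_\iota$ that vanish identically. At least one remains, and the remaining ones belong to $\mathcal G$. Dividing by the largest remaining power of $L$ and letting $k\to\infty$, we find that one of them vanishes at $\pi$. So the complement of our set is closed.
\qed

The points of $\mathcal P$ with all coordinates in $\mathbb Q(i)$ are dense. By Lemma~\ref{lem:open}, we can choose one at which no element of $\mathcal G$ vanishes and such that $|R_l|<\eta|A|$ for $0\le l\le6$. By Lemma~\ref{lem:hex}, different names then give different points, and $\mathbf{\Lambda2}$ holds.

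The finitely many numbers $f,f',f''$ in~\eqref{eq:form} lie in $\mathbb Q(i)$ and depend linearly on $(A,R_0,\dots,R_6)$. Multiplying these eight parameters by a common denominator dilates $\Lambda$ into $\Z[i]$, which gives $\mathbf{\Lambda1}$. Finally, the nonzero carriers of stage $j$ have modulus $2^{j/2}|A|$, and by~\eqref{eq:period} the labels and the vectors $V_h$ are $O(\eta\,2^{j/4}|A|)$. This gives $\mathbf{\Lambda3}$ and concludes the proof of Theorem~\ref{thm:set}.
\qed

\begin{thebibliography}{HPTV}

\bibitem[BCEI]{BC} A.~Biasi, B.~Cownden, O.~Evnin, A.~Iturbe Jabaloyes, \emph{Coherent energy cascades in nonlinear disordered Hamiltonians}, arXiv:2609.36009.

\bibitem[BG]{BG} A.~Biasi, P.~G\'erard, \emph{Energy cascades and condensation via coherent dynamics in Hamiltonian systems}, arXiv:2412.03663.

\bibitem[B]{B} J.~Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), 32--56.

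\bibitem[CF]{CF} R.~Carles, E.~Faou, \emph{Energy cascades for NLS on the torus}, Discrete Contin. Dyn. Syst. 32 (2012), 2063--2077.

\bibitem[Ch]{Ch} X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem[CK+]{CK} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem[DSZ]{DSZ} A.~Delshams, A.~Simon, P.~Zgliczy\'nski, \emph{Shadowing of non-transversal heteroclinic chains}, J. Differential Equations 264 (2018), 3619--3663.

\bibitem[DZ]{DZ} A.~Delshams, P.~Zgliczy\'nski, \emph{Shadowing of non-transversal heteroclinic chains in lattices}, arXiv:2406.00398.

\bibitem[GK]{GK} M.~Guardia, V.~Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.

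\bibitem[H]{H} Z.~Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.

\bibitem[HPTV]{HPTV} Z.~Hani, B.~Pausader, N.~Tzvetkov, N.~Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4; arXiv:1311.2275.

\bibitem[KM]{KM} M.~Kac, P.~van Moerbeke, \emph{On an explicitly soluble system of nonlinear differential equations related to certain Toda lattices}, Adv. Math. 16 (1975), 160--169.

\bibitem[Ku]{Ku} W.~Kulpa, \emph{The Poincar\'e--Miranda theorem}, Amer. Math. Monthly 104 (1997), 545--550.

\bibitem[ZG]{ZG} P.~Zgliczy\'nski, M.~Gidea, \emph{Covering relations for multidimensional dynamical systems}, J. Differential Equations 202 (2004), 32--58.

\end{thebibliography}

\end{document}
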